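\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\CO}{\mathcal O}
\newcommand{\CM}{\mathcal M}
\newcommand{\CG}{\mathcal G}
\newcommand{\CV}{\mathcal V}
\newcommand{\CX}{\mathcal X}
\newcommand{\Mbar}{\overline{\mathcal M}_g}
\newcommand{\Hbar}{\overline{\mathcal H}_g}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{The geography of fibrations of a given genus}
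\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For each $g\geq2$ we determine, up to a finite set, the pairs of integers $(K_f^2,\chi_f)$ attained by relatively minimal fibrations of genus $g$. Besides the classical inequalities, the only restriction is an explicit semigroup condition on finitely many lines parallel to the line of minimal slope. In particular, for each $g\geq3$, every sufficiently large multiple of $4$ is the signature of a Kodaira fibration of genus $g$. Outside a strip along the line of maximal slope, the fibrations can be taken with trivial vertical fundamental group.
\end{abstract}

\section{Introduction}
All varieties are complex. The geography problem for surfaces of general type asks which pairs $(K_X^2,\chi(\CO_X))$ occur. A weaker form asks only for the quotients $K_X^2/\chi(\CO_X)$; see Sommese \cite{So84} and, in the simply connected case, Roulleau--Urz\'ua \cite{RU15}.

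Both forms have relative versions. Let $f\colon X\to B$ be a relatively minimal fibration of genus $g\geq2$ which is not locally trivial. Put $K_f^2=\omega_{X/B}^2$, $\chi_f=\deg f_*\omega_{X/B}$ and $e_f=12\chi_f-K_f^2$. Then \cite{Xi85,Xi87,CH88}
\begin{equation}\label{eq:cone}
\frac{4(g-1)}g\,\chi_f\leq K_f^2\leq\lambda_M(g)\,\chi_f,\qquad
\lambda_M(g)=\begin{cases}7,&g=2,\\12,&g\geq3.\end{cases}
\end{equation}
The equality $K_f^2=12\chi_f$ characterizes the smooth fibrations, called Kodaira fibrations. The geography problem for fibrations goes back to Xiao (cf. \cite[\S1.1]{AK02}): \emph{which lattice points of the sector \eqref{eq:cone} are attained?}

Partial answers are due to Xiao \cite{Xi85} in genus two and to Chen \cite{Ch87} for hyperelliptic fibrations. The weaker form is settled: by the paper of Liu and Lu \cite{LL24} and the earlier work quoted there, every rational slope $K_f^2/\chi_f$ allowed by \eqref{eq:cone} occurs. Liu and Lu also consider the vertical fundamental group $\CV_f$, the image in $\pi_1(X)$ of the fundamental group of a general fiber. They obtain slopes tending to $12$ with $\CV_f=\{1\}$ for each $g\geq3$, obtain all rational slopes in $[8/3,12)$ for $g=3$, and conjecture the corresponding statement for $g>3$.

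In this paper we solve the problem for the pairs themselves, in every genus, with finitely many exceptions. Put
$$\alpha_i=2i(g-1-i)\quad\big(1\leq i\leq[\tfrac{g-1}2]\big),\qquad \beta_j=4j(g-j)-g\quad\big(1\leq j\leq[\tfrac g2]\big).$$
We call a pair $(x,y)$ of positive integers \emph{$g$-admissible} if $x\leq\lambda_M(g)y$ and there are integers $a_i,b_j\geq0$ such that
\begin{equation}\label{eq:adm}
gx-4(g-1)y=\sum a_i\alpha_i+\sum b_j\beta_j,\qquad x\equiv\sum b_j\pmod2 .
\end{equation}
Such integers always exist when $gx-4(g-1)y\geq2(g-2)(3g-4)$, see Lemma \ref{lem:nec}.

\begin{theorem}\label{thm1}
For each $g\geq2$ there is a number $y_0(g)$ with the following property. A pair of integers $(x,y)$ with $y\geq y_0(g)$ equals $(K_f^2,\chi_f)$ for a relatively minimal fibration $f$ of genus $g$ if and only if it is $g$-admissible. In that case $f$ can be taken semistable, and moreover with $\CV_f=\{1\}$ if $x\leq\lambda_M(g)y-(8g+4)$.
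\end{theorem}

The main difficulty lies on and next to the line $x=12y$. The signature of a Kodaira fibration is $4\chi_f$. By Meyer \cite{Me73}, every multiple of $4$ is the signature of a differentiable surface bundle of any given fiber genus $g\geq3$. The classical holomorphic constructions involve base changes which make the signature highly divisible, cf. \cite{Ko67,LLR}. The case $x=12y$ of Theorem \ref{thm1} shows that no further divisibility is forced.

\begin{theorem}\label{thm2}
For each $g\geq3$, every sufficiently large multiple of $4$ is the signature of a Kodaira fibration of genus $g$.
\end{theorem}

The cases $g=2,3$ of Theorem \ref{thm1} also treat the problem when the genus is not prescribed.

\begin{corollary}
All but finitely many pairs of integers with $2y\leq x\leq12y$ are the invariants $(K_f^2,\chi_f)$ of a semistable fibration of genus $2$ or $3$.
\end{corollary}

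\begin{remark}
(1). For $g=2$, every nonzero lattice point of \eqref{eq:cone} is admissible. For $g=3$ the excluded ones are those with $3x-8y\in\{1,3\}$. For $g=4$ they are those with $x-3y\in\{0,1\}$ and $x$ odd.

(2). Every rational ray in \eqref{eq:cone} contains infinitely many admissible points. So Theorem \ref{thm1} includes the conjecture of \cite{LL24} recalled above.

(3). To remove singular fibers from a fibration while keeping track of $\chi_f$, we attach to each degeneration a class in an abelian group, and prove that certain classes vanish (Section \ref{sec:local}). The group resembles Wiesend's class group \cite{Wi07}. The arguments use linkage of curves \cite{PS74} and the divisibility argument of Suslin's rigidity theorem \cite{Su83}.
\end{remark}

\section{Preliminaries}
\subsection{Moduli spaces and modular invariants}\label{sec:mod}
Let $\CM_g\subset\Mbar$ be the moduli stacks of smooth and of stable curves, $\Delta$ the boundary, and $\Hbar$ the closure of the hyperelliptic locus. Let $\lambda$ be the Hodge class and $\delta=\sum\delta_i$ the boundary class. A semistable fibration corresponds to a morphism $B\to\Mbar$, and then $\chi_f=\lambda\cdot B$ and $e_f=\delta\cdot B$. A relatively minimal fibration is semistable if and only if its local monodromies on $H^1$ are unipotent.

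We need a model of $\CM_g$ with small boundary which carries a family of curves. Let $g\geq3$, let $M'$ be the moduli space of curves with symplectic level-$3$ structure, and let $G=\mathrm{Sp}_{2g}(\Z/3)$. Take the closure of the Torelli locus in the Satake compactification, and let $Y'$ be its normalization in $\C(M')$. Then $M'$ is open in $Y'$, with complement of codimension at least two. Choose a representation $W$ of $G$ such that the complement of the free locus $P^\circ\subset\PP(W)$ has codimension at least two. Put
$$Y=(Y'\times\PP(W))/G,\qquad U=(M'\times P^\circ)/G,\qquad Z=Y\setminus U .$$
Thus $Y$ is normal and projective, $U$ is smooth, and $\operatorname{codim}Z\geq2$. The class $\lambda$ is pulled back from the Satake compactification, so it is $\Q$-Cartier on $Y$.

The morphism $U\to\CM_g$ is the projectivization of a vector bundle, minus a closed subset of codimension at least two in each fiber. Taking a general section of a very positive twist of this bundle, we get:
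\begin{enumerate}
\item[(L)] Let $B$ be a smooth projective curve and $\Sigma\subset B$ a finite set. Every morphism $B\setminus\Sigma\to\CM_g$ lifts to $U$. The lift may be required to approximate given lifts over the punctured formal discs at the points of $\Sigma$.
\end{enumerate}
For $g=2$ we define $Y,U,Z$ in the same way, using curves of compact type in place of smooth curves. Again $\operatorname{codim}Z\geq2$.

\subsection{Hyperelliptic fibrations}
\begin{example}\label{exa:double}
Let $P\to B$ be a geometrically ruled surface with fiber $F$. Let $R\equiv-(g+1)K_{P/B}+nF$ be a $2$-divisible reduced curve without vertical components. Suppose that its singularities lie in distinct fibers, and consist of $a_i$ points of type $z^{2i+2}=t^{2i+2}$ and $b_j$ points of type $z^{2j+1}=t^{4j+2}$. Here $t$ is a parameter on $B$, and $i,j$ range as in \eqref{eq:adm}. The canonical resolution of the double cover branched along $R$ has one vertical $(-1)$-curve for each point of the second kind. Contracting these curves gives a relatively minimal fibration with
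\begin{equation}\label{eq:double}
\begin{aligned}
\chi_f&=\tfrac12gn-\sum\tfrac12i(i+1)a_i-\sum j^2b_j,\\
K_f^2&=2(g-1)n-\sum2i^2a_i-\sum(2j-1)^2b_j .
\end{aligned}
\end{equation}
These numbers satisfy \eqref{eq:adm}. The fibration is semistable if, away from the singular points, $R$ has at most simple tangencies with the fibers.
\end{example}

\begin{lemma}\label{lem:nec}
\emph{(i)} Condition \eqref{eq:adm} holds whenever $gx-4(g-1)y\geq2(g-2)(3g-4)$.

\emph{(ii)} If $f$ is hyperelliptic, or if $\chi_f\geq(3g-4)(6g-1)$, then $(K_f^2,\chi_f)$ is $g$-admissible.
\end{lemma}
\begin{proof}
(i) For $g=2$ take $b_1=x-2y$. For $g\geq3$ the interval $\big[\frac{2(x-y)}{3g-4},\frac{x-2y}{g-2}\big]$ has length at least $2$, so it contains an even integer $n$. Take $a_1=\frac12(3g-4)n-(x-y)$ and $b_1=x-2y-(g-2)n$.

(ii) Let $f$ be hyperelliptic, with singularity indices $s_3,\dots,s_{g+2}\geq0$ in the sense of Xiao; here $s_{g+2}=0$ if $g$ is even. Eliminating $s_2$ from Xiao's formulas (\cite{Xi91}, reproved in \cite[\S2.2]{LZ}) gives
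$$gK_f^2-4(g-1)\chi_f=\sum\alpha_is_{2i+2}+\sum\beta_js_{2j+1}+(g^2-1)s_{g+2}.$$
By the same reference, blowing up $X$ in $2s_{g+2}+\sum s_{2j+1}$ points gives a finite double cover of a smooth surface. Such a cover has even $K^2$, so $K_f^2\equiv\sum s_{2j+1}\pmod 2$. Finally, for odd $g$,
$$g^2-1=\begin{cases}
4\alpha_1+\frac{g-5}4\alpha_2,&g\equiv1\pmod4,\\
4\alpha_1+\frac{g-3}8\alpha_4,&g\equiv3\pmod8,\\
3\alpha_1+\frac{g-7}8\alpha_2+\alpha_{(g-1)/2},&g\equiv7\pmod8.
\end{cases}$$
Hence \eqref{eq:adm} holds.

Let $f$ be non-hyperelliptic. Let $\mu_1>\dots>\mu_m\geq0$ be the Harder--Narasimhan slopes of $f_*\omega_{X/B}$. The $i$-th step of the filtration, of rank $r_i$, cuts out on a general fiber a linear system whose moving part has some degree $d_i$. Put $\mu_{m+1}=0$ and $d_{m+1}=2g-2$. Xiao \cite{Xi87} proves
$$K_f^2\geq\sum_{i=1}^m(d_i+d_{i+1})(\mu_i-\mu_{i+1}),\qquad K_f^2\geq(2g-2)(\mu_1+\mu_m).$$
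By Clifford's theorem $d_i+d_{i+1}\geq4r_i-1$ for $i<m$, so the first inequality gives $K_f^2\geq4\chi_f-\mu_1-3\mu_m$. By Max Noether's theorem,
$$K_f^2+\chi_f=\deg f_*\omega_{X/B}^{\otimes2}\geq6(g-1)\mu_m.$$
Combining these, we get $(6g-1)K_f^2\geq(24g-26)\chi_f$. This says that $gK_f^2-4(g-1)\chi_f\geq\frac{2g-4}{6g-1}\chi_f$, and (i) applies.
\end{proof}

\subsection{The fundamental group}
Let $f_\star$ be the fibration given by the double cover of $\PP^1\times\PP^1$ branched along a general curve of bidegree $(2g+2,2)$, and let $B_\star$ be its base. It has $8g+4$ singular fibers, each irreducible with one node. It is classical that its vanishing cycles form one orbit under the monodromy and include the standard chain of $2g+1$ curves. They therefore normally generate the fundamental group of the fiber.

\begin{lemma}\label{lem:pi}
Let $S^\circ$ be a smooth surface with a family of smooth curves of genus $g$. Suppose that dense open parts of $f_\star$ and of a semistable fibration $f$ are induced by maps $B_\star^\circ\to S^\circ$ and $B^\circ\to S^\circ$. Suppose that $\pi_1(B^\circ)\to\pi_1(S^\circ)$ is surjective, and that parallel transport in $S^\circ$ identifies some vanishing cycle of $f$ with one of $f_\star$. Then $\CV_f=\{1\}$.
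\end{lemma}
\begin{proof}
The set of vanishing cycles of $f$ is invariant under $\pi_1(S^\circ)$, so it contains all those of $f_\star$. Each of them is null-homotopic in the total space of $f$.
\end{proof}

The surjectivity holds when $B^\circ$ is a general hyperplane section for a locally closed embedding of $S^\circ$, by the Lefschetz theorem for quasi-projective varieties \cite[II.5.1]{GM88}.

\section{Local classes of degenerations}\label{sec:local}
In this section $g\geq3$. We write $d\Z$ for the subgroup of $\Z$ generated by the numbers $\chi_f$ of the Kodaira fibrations of genus $g$. Every complete curve in $U$ has $\lambda$-degree in $d\Z$.

\subsection{The class group}
An \emph{arc} is a point $\gamma\in U(\C((t)))$ whose extension $\Spec\C[[t]]\to Y$ sends the closed point into $Z$. Let $\nu(\gamma)$ be the order of the ideal $I_Z$ along $\gamma$.

Let $n=\dim Y$. Choose finitely many finite morphisms $\pi\colon Y\to\PP^n$ such that at each point of $U$ one of them is \'etale. The sum of the zeroth Fitting ideals of the sheaves $\Omega_\pi$ contains $I_Z^c$ for all large $c$. Fix such a $c\geq1$. Then for every arc $\gamma$, one of the $\pi$ satisfies
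\begin{equation}\label{eq:jac}
\operatorname{length}\gamma^*\Omega_\pi\leq c\,\nu(\gamma).
\end{equation}
Two arcs $\gamma,\gamma'$ are \emph{close} if they agree modulo $t^{c\nu(\gamma)+1}$ as maps to $Y$. This is an equivalence relation with $t$-adically open classes.

By a \emph{curve} in $Y$ we mean a morphism $b\colon B\to Y$ from a smooth projective curve, possibly disconnected, which maps no component into $Z$. After a choice of formal parameters it has one arc at each point of $b^{-1}(Z)$. Put $\deg b=\lambda\cdot B\in\Q$. Let $\CG$ be the abelian group generated by $\Q$ and by symbols $[\gamma]$, with the relations
\begin{itemize}
\item $[\gamma]=[\gamma']$ if $\gamma$ and $\gamma'$ are close;
\item $\sum[\gamma_i]=\deg b$ if $\gamma_i$ are the arcs of a curve $b$.
\end{itemize}

\begin{proposition}\label{prop:link}
\emph{(i)} A rational number which vanishes in $\CG$ lies in $d\Z$.

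\emph{(ii)} If $[\gamma]=0$, then there is a connected curve in $Y$ with exactly one arc, and this arc is close to $\gamma$.
\end{proposition}
\begin{proof}
We work in $Y_1=Y\times\PP^1$, with coordinate $u$ on $\PP^1$. The subset $Z_1=Z\times\PP^1$ has dimension at most $n-1$. Degrees are taken with respect to $\lambda$. We shall use the following fact three times.
\begin{enumerate}
\item[($*$)] Let $P_i\in Z_1$ be finitely many points, and $u_i=u-u(P_i)$. Let $Q\subset Y_1$ be a closed subscheme of pure dimension one which meets $Z_1$ at most in the $P_i$. For each $i$ let $\phi_i$ be an $n$-tuple in the completed ideal of $Q$ at $P_i$ such that $(u_i,\phi_i)$ is a system of parameters. Then for every $l$ there is a one-dimensional complete intersection $V=\{F_1=\dots=F_n=0\}\supset Q$, meeting $Z_1$ only in the $P_i$, with $F\equiv\phi_i\bmod\fm_{P_i}^l$. Moreover $\deg V\in d\Z$.
\end{enumerate}
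Indeed, by Serre vanishing there are forms of large degree vanishing on $Q$ with the given jets, and their differences have no base point outside $Q\cup\{P_i\}$. A general choice gives $V$. It is numerically equivalent to a general complete intersection, which misses $Z_1$. This proves $(*)$.

For large $l$ the ideals $(u_i,F)$ and $(u_i,\phi_i)$ coincide. Since $Y_1$ is smooth at the generic points of $V$, the associativity formula for multiplicities says that the multiplicity of this ideal is the order of $u_i$ on the cycle $[V]$ at $P_i$.

A disjoint union of curves is a curve, so every relation in $\CG$ comes from a difference of two curves. In case (i), our number is thus $\deg b'-\deg b$, where $b,b'$ have arcs $\gamma_1,\dots,\gamma_r$ and $\gamma_1',\dots,\gamma_r'$, and $\gamma_i$ is close to $\gamma_i'$. In case (ii) we have two such curves, except that $b'$ has one more arc $\gamma_0'$, close to $\gamma$. We may discard the components which miss $Z$.

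Choose rational functions $u$ on both curves which agree to high order with $i+t$ at the arcs of index $i$. We obtain reduced curves $B,B'\subset Y_1$. They meet $Z_1$ in the same distinct points $P_1,\dots,P_r$, and in case (ii) $B'$ also meets it in a point $P_0$. At each of these points they have a single branch, with parameter $u_i$. We identify this branch with the graph of the corresponding arc.

\emph{Step 1.} At $P_i$, $i\geq1$, choose $\pi$ as in \eqref{eq:jac}, and let $a$ be the length occurring there. In affine coordinates on $\PP^n$ put $\phi_i=\pi-\pi(\gamma_i(u_i))$. Apply $(*)$ to $B$ with $l$ large, obtaining $V$ and $F$.

Let $I$ be the ideal of $B$ in $\widehat\CO_{V,P_i}$. Then $I/I^2=\gamma_i^*\Omega_Y/(dF)$ has length $a$. In particular $B$ has multiplicity one in $V$. Write $[V]=B+[R]$, where $R$ is the union of the other one-dimensional primary components. The zeroth Fitting ideal of $I$ annihilates $I$, and restricts on $B$ to that of $I/I^2$. Hence there is $h\in\widehat\CO_{Y_1,P_i}$ of order $a$ on $B$ with $hI_B\subset(F)$. It follows that $h$ lies in the ideal of $R$.

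\emph{Step 2.} The arcs $\gamma_i,\gamma_i'$ agree modulo $u_i^{a+1}$. So on $B'$ the function $h$ has order $a$, and each $F_j$ has order greater than $a$. In particular $B'$ and $R$ have no common component. Choose $c_j\in u_i\C[[u_i]]$ such that $F_j-c_jh$ vanishes on $B'$. These $n$ functions lie in the ideal of $B'\cup R$, and together with $u_i$ they generate $(u_i,F)$.

Apply $(*)$ to $B'\cup R$ with these tuples, using at $P_0$ a tuple as in Step 1. We obtain $V'$ and $F'$ with $[V']=B'+[R]+R'$ and $R'\geq0$. For $i\geq1$, the function $u_i$ has the same order on $[V]$ and on $[V']$ at $P_i$. Hence $R'$ avoids $P_1,\dots,P_r$. In case (i) it therefore misses $Z_1$, and
$$\deg B'-\deg B=\deg V'-\deg V-\deg R'\in d\Z .$$

\emph{Step 3.} In case (ii), let $Q$ be the union of the one-dimensional primary components of $V'$ through $P_0$, other than the one in $B'$. It meets $Z_1$ at most in $P_0$. Apply $(*)$ to $Q$, the single point $P_0$ and the tuple $F'$, obtaining $V''$ and $F''$. The effective cycle $[V'']-[Q]$ meets $Z_1$ only in $P_0$, where $u_0$ has order one on it. So it has a component with exactly one arc.

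The point $\gamma_0'\in U(\C((u_0)))$ is a nondegenerate zero of $F'$. By the implicit function theorem, $F''$ has a zero tending to $\gamma_0'$ as $l\to\infty$. For large $l$ this zero is close to $\gamma$ and is not a branch of $Q$. It is therefore the arc just found.
\end{proof}

A \emph{degeneration} is a stable curve of genus $g$ over $\C[[t]]$ with smooth generic fiber and singular special fiber. It is \emph{simple} if the special fiber has one node and the total space is regular. Its generic fiber lifts to an arc, and we define its class to be the class of that arc.

\begin{lemma}\label{lem:class}
\emph{(i)} The class $[\xi]$ of a degeneration $\xi$ depends neither on the lift nor on the parameter $t$.

\emph{(ii)} If $\xi_i$ are the degenerations of a semistable fibration $f$, then $\sum[\xi_i]=\chi_f$ in $\CG$.

\emph{(iii)} For each $\xi$ there is $k$ such that all degenerations congruent to $\xi$ modulo $t^k$ have class $[\xi]$. A single value $k=k_1$ serves for all simple degenerations of compact type.
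\end{lemma}
\begin{proof}
By truncation in \'etale coordinates, a $\C((t))$-point of a smooth variety can be approximated by branches of algebraic curves. Thus every arc is close to an arc of a curve, and the defining relations show that the parameter is irrelevant.

Now approximate two lifts $\gamma_1,\gamma_2$ of $\xi$ simultaneously, in $U\times_{\CM_g}U$. We get curves $b_1,b_2\colon B\to Y$ with the same moduli map, whose arcs at a point $p$ are close to $\gamma_1,\gamma_2$. By (L) there is a third lift which is close to $b_2$ at $p$, close to $b_1$ at the other points of $b_1^{-1}(Z)$, and has no further arcs. Comparing it with $b_1$ gives $[\gamma_1]=[\gamma_2]$. This proves (i), and (ii) follows from (L).

The first part of (iii) holds because the smooth morphism $U\to\CM_g$ is open on $\C((t))$-points. For the second, define $\widehat U\supset U$ like $U$, using curves of compact type. It is smooth over the stack of these curves, and maps to $Y$. The pullback of $I_Z$ to $\widehat U$ contains $I_\Delta^m$ for some $m$. Congruent degenerations have congruent lifts to $\widehat U$, so $k_1=cm+1$ will do.
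\end{proof}

\subsection{Reciprocity and rigidity}
Let $S$ be a smooth projective surface with a morphism to $Y$, such that the reduced inverse image of $Z$ is a divisor $D$. A \emph{transversal} is a smooth formal curve in $S$ meeting $D$ transversally at a smooth point. It defines an arc, and also a Cartier divisor on each thickening $kD$.

\begin{lemma}\label{lem:rec}
For some $k$ there is a homomorphism $\rho\colon\Pic(kD)\to\CG$ such that $\rho(\CO(\gamma))=[\gamma]$ for every transversal $\gamma$, and $\rho(L|_{kD})=\lambda\cdot L$ for every $L\in\Pic(S)$.
\end{lemma}
\begin{proof}
Let $I_Z\CO_S\supset I_D^m$ and $k=cm+1$. Then $[\gamma]$ depends only on $\gamma\cap kD$. Call a divisor $A$ on $kD$ \emph{simple} if it is a sum of transversals through distinct points, and let $[A]$ be the sum of their classes. A sufficiently positive linear system on $kD$ has simple members avoiding any given finite set. In particular, the transversals generate $\Pic(kD)$. It remains to show that $\sum n_i\gamma_i\sim L|_{kD}$ implies $\sum n_i[\gamma_i]=\lambda\cdot L$.

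Suppose first that $A$ is a simple member of the linear system of $H|_{kD}$, where $H^1(S,H(-kD))=0$. Then $A$ is cut out by a member of $|H|$. This is a curve in $Y$, so $[A]=\lambda\cdot H$.

In general, write the given divisor as a sum of terms $\pm\gamma$. For each term choose $A_\gamma$ such that $\gamma+A_\gamma$ is a simple member of a system as above, with the $A_\gamma$ pairwise disjoint. This reduces us to a relation $A_+-A_-\sim L|_{kD}$ with $A_\pm$ simple. Now take $H$ sufficiently ample, and a simple $A$ disjoint from $A_\pm$ with $A_-+A\sim H|_{kD}$. Then $[A_-+A]=\lambda\cdot H$ and $[A_++A]=\lambda\cdot(H+L)$.
\end{proof}

\begin{lemma}\label{lem:princ}
Let $o$ be a point of a normal surface $S_0$, with a family of smooth curves over $S_0\setminus\{o\}$. Suppose that the map to the Satake compactification extends to $o$, with value outside the Torelli image of $\CM_g$. Let $\psi\in\CO_{S_0,o}$ be nonzero. If the branches of $\operatorname{div}\psi$ at $o$ give degenerations $\xi_i$ and have multiplicities $n_i$, then $\sum n_i[\xi_i]=0$.
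\end{lemma}
\begin{proof}
Near $o$, a general section of the vector bundle of Section \ref{sec:mod} lifts the family to $U$ outside a finite set. After shrinking $S_0$, this set is $\{o\}$. Compactify $S_0$, and blow up over $o$ and at infinity, until Lemma \ref{lem:rec} applies and the branches are transversals $\gamma_i$.

The fiber over $o$ is a connected component of $D$. Near it we have $\operatorname{div}\psi=\sum n_i\gamma_i+E$, with $E$ supported on this fiber. Hence $\sum n_i\gamma_i\sim\CO(-E)|_{kD}$. Finally $\lambda\cdot E=0$, since the fiber is contracted in the Satake compactification.
\end{proof}

\begin{lemma}\label{lem:rig}
Let $T$ be a smooth irreducible curve. For $j=1,\dots,r$ let $(\xi_{j,\tau})_{\tau\in T}$ be simple degenerations of compact type whose reductions modulo $t^{k_1}$ form a morphism $T\times\Spec\C[t]/(t^{k_1})\to\Mbar$. If $\sigma(\tau)=\sum n_j[\xi_{j,\tau}]$ is killed by a fixed integer $m>0$ for all $\tau$, then $\sigma$ is constant.
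\end{lemma}
\begin{proof}
The assertion is Zariski local on $T$. By smoothness we may thus lift the $j$-th morphism to $\widehat U$, and extend it to an \'etale neighborhood of $T\times\{0\}$ in $T\times\mathbb A^1$. Compactify this neighborhood to a surface $(S_j,D_j)$ as in Lemma \ref{lem:rec}. The curves $\{\tau\}\times\mathbb A^1$ give transversals of class $[\xi_{j,\tau}]$. They define a morphism from $T$ to the Picard scheme of a thickening of $D_j$.

So $\sigma$ is the composite of a morphism $a$ from $T$ to a product of Picard schemes with a homomorphism of abstract groups. The differences $a(\tau)-a(\tau')$ generate a connected commutative algebraic group, which is divisible. Its image in $\CG$ is divisible and killed by $m$, hence zero.
\end{proof}

\subsection{Two vanishing results}
Let $C$ be a smooth curve of genus $g-1$, with canonical bundle $K$. We consider two kinds of morphisms $\iota\colon C\to\Delta$, and put $N=\iota^*\CO(\Delta)$.
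\begin{enumerate}
\item[(a)] The curve $\iota(p)$ is obtained by attaching a fixed elliptic curve $E$ to $C$ at $p$. Then $N\cong K^{-1}$.
\item[(b)] The curve $\iota(p)$ is obtained by identifying $p$ with $\alpha(p)$, where $\alpha$ is an automorphism of $C$ without fixed points. Then $N\cong K^{-2}$.
\end{enumerate}
Let $\widehat N$ be the completion of the total space of $N$ along the zero section. A \emph{tube} is a morphism $\Phi\colon\widehat N\to\Mbar$ which extends $\iota$ and induces the identity on $N$. In case (a) we also require $\Phi$ to be \emph{even}: multiplication by $-1$ on $\widehat N$ lifts to an involution of the family, acting as $(1_C,-1_E)$ over the zero section. Even degenerations are defined in the same way, using $t\mapsto-t$. The restriction $\Phi_p$ of a tube to the fiber over $p$ is a simple degeneration.

\begin{lemma}\label{lem:tube}
\emph{(i)} Tubes exist. Every simple degeneration with special fiber $\iota(p)$, assumed even in case \emph{(a)}, is $\Phi_p$ for some tube $\Phi$.

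\emph{(ii)} In case \emph{(a)} there is an $\operatorname{Aut}(C)$-equivariant tube. If $C$ varies in a family over a smooth affine curve, then tubes given over two points extend to a family of tubes.

\emph{(iii)} For every tube, $p\mapsto[\Phi_p]$ induces a homomorphism $\Pic(C)/\langle N\rangle\to\CG$.
\end{lemma}
\begin{proof}
We first show that, for $j\geq1$ and $p\in C$,
\begin{equation}\label{eq:van}
H^1\big(C,K^{2j}(-p)\big)=0,\qquad H^1\big(C,\iota^*T_\Delta\otimes K^{2j}(-p)\big)=0 .
\end{equation}
The first equality holds for degree reasons. In case (b), the fiber of $\iota^*\Omega_\Delta$ at $v$ is $H^0(K^2(v+\alpha v))$. So the second group is dual to
$$H^0\Big(C\times C,\ \big(K^{1-2j}(p)\boxtimes K^2\big)(\Gamma_{\rm id}+\Gamma_\alpha)\Big),$$
where $\Gamma_{\rm id},\Gamma_\alpha$ are the graphs. On $C\times\{q\}$ this bundle is $K^{1-2j}(p+q+\alpha^{-1}q)$. Its degree is negative unless $C$ has genus two and $j=1$. In that case it has a section only if two of the three points are conjugate under the hyperelliptic involution. This fails for general $q$, as $\alpha$ is not that involution. In case (a) the same argument applies without $\Gamma_\alpha$, and the modulus of $E$ contributes a trivial summand. This proves \eqref{eq:van}.

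We construct $\Phi$ order by order. In case (a) we work in the moduli space of curves of compact type with level-$3$ structure. It is a smooth variety, \'etale over $\Mbar$, and there evenness is equivariance for the element $(1_C,-1_E)$ of $G$.

The first order term of $\Phi$ is a splitting of $\iota^*T_{\Mbar}\to N$. In case (a) it is given by the $(-1)$-eigenline. In case (b) the local splittings form a torsor under $\iota^*T_\Delta\otimes K^2$. The local extensions to order $m\geq2$ form a torsor under $\iota^*T_{\Mbar}\otimes N^{-m}$, or under its invariant part in case (a). In case (b) this sheaf is an extension of $K^{2m-2}$ by $\iota^*T_\Delta\otimes K^{2m}$. In case (a) the invariant part is $\iota^*T_\Delta\otimes K^m$ for even $m$, and $K^{m-1}$ for odd $m$. By \eqref{eq:van}, each of these torsors has a global section with any prescribed value at $p$. This gives (i).

A finite group acting on an affine space has a fixed point, so the successive extensions can be taken equivariant. In a family over an affine curve, \eqref{eq:van} and base change show that the torsors have sections with prescribed restrictions to two fibers. This gives (ii).

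For (iii), let $(S_0,o)$ be the normal cone obtained by contracting the zero section of $N$. By Grothendieck's existence theorem and Artin approximation \cite{Ar69}, $\Phi$ agrees to any given order with a family of stable curves over the inverse image in $N$ of an \'etale neighborhood of $o$. The zero section is contracted in the Satake compactification, so Lemma \ref{lem:princ} applies. A section of $N^{-j}$ with divisor $\sum n_ip_i$ is a function on $S_0$, whose branches are the fibers over the $p_i$. If the approximation is good enough, Lemma \ref{lem:class}(iii) gives $\sum n_i[\Phi_{p_i}]=0$. As $N^{-1}$ is ample, this proves (iii).
\end{proof}

\begin{proposition}\label{prop:tail}
\emph{(i)} There is a semistable fibration of genus $g$ with $e_f=1$.

\emph{(ii)} Let $\xi$ be an even simple degeneration whose special fiber is an elliptic curve $E$ attached at a Weierstrass point $w$ of a hyperelliptic curve $C_1$. Then $[\xi]=0$.
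\end{proposition}
\begin{proof}
Let $\Gamma$ be the dihedral group of order $4(g-2)$, generated by involutions $a,b$, and let $\epsilon=(ab)^{g-2}$. Let $C_2\to\PP^1$ be the $\Gamma$-cover with branch cycles $(a,a,b,b\epsilon,\epsilon)$ over points $z_1,\dots,z_5\in\C$. It has genus $g-1$. Take a $\Gamma$-equivariant tube $\Psi$ of kind (a) for $C_2$ and $E$.

No nontrivial automorphism of $C_2$ fixes a nonzero tangent vector. So $\Gamma$ acts freely on the punctured cone $S_0\setminus\{o\}$, and the family descends to the quotient. Let $p\in C_2$ be an unramified point, lying over $z_0\in\C$. The invariant quadratic differential
$$\frac{(z-z_0)\,dz^2}{(z-z_1)\cdots(z-z_5)}$$
has as divisor the orbit of $p$. As a function on $S_0/\Gamma$ it therefore has a single branch, of multiplicity one, which gives the degeneration $\Psi_p$. Approximating the equivariant family over an \'etale neighborhood of the vertex of $S_0/\Gamma$, we get from Lemma \ref{lem:princ} that
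\begin{equation}\label{eq:dih}
[\Psi_p]=0 .
\end{equation}

(i) The arcs giving simple degenerations of compact type form an open set. Fix a lift $\gamma$ of $\Psi_p$. Since $c$ may be taken as large as we like, we may assume that all arcs close to $\gamma$ lie in this set. Now apply Proposition \ref{prop:link}(ii).

(ii) Choose a tube for $C_1$ whose restriction over $w$ is $\xi$. Join $C_1$ and $C_2$ by a family $(C_\tau)$ of smooth curves over a smooth irreducible affine curve $T$. We have $(2g-4)w\sim K_{C_1}$, and the $(2g-4)$-th roots of the canonical bundles form a finite \'etale cover of $T$. Pass to the component through $\CO(w)$, and write the root as a difference of two general relatively very ample divisors. After a further finite base change and shrinking, we have points $\tau_1,\tau_2\in T$ with fibers $C_1,C_2$, and sections $p_j$, such that $D_\tau=\sum n_jp_j(\tau)$ satisfies
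$$(2g-4)D_\tau\sim K_{C_\tau},\qquad D_{\tau_1}\sim w,$$
and such that \eqref{eq:dih} applies to every $p_j(\tau_2)$.

Extend the two tubes to a family $\Phi^\tau$, and put $\sigma(\tau)=\sum n_j[\Phi^\tau_{p_j(\tau)}]$. By Lemma \ref{lem:tube}(iii), $(2g-4)\sigma(\tau)=0$ and $\sigma(\tau_1)=[\xi]$. By \eqref{eq:dih}, $\sigma(\tau_2)=0$. Lemma \ref{lem:rig} now gives $[\xi]=0$.
\end{proof}

\begin{proposition}\label{prop:node}
Let $C$ be the curve $w^2=q(z^g)$, where $q$ is a quadratic polynomial with distinct nonzero roots. Let $p,p'$ be its two points over $z=0$. If $\eta$ is a simple degeneration with special fiber $C/(p\sim p')$, then $4g(g-2)[\eta]=0$.
\end{proposition}
\begin{proof}
Let $\alpha(z,w)=(e^{2\pi i/g}z,-w)$. It exchanges $p$ and $p'$, and also the two points at infinity, so it has no fixed point. By Lemma \ref{lem:tube}, $\eta=\Phi_p$ for a tube of kind (b). The map from $C$ to the conic $w^2=q(v)$ has degree $g$ and is totally ramified at $p$ and $p'$. Hence $gp\sim gp'$. Since $K\sim(g-2)(p+p')$, we get $4g(g-2)p\sim2gK$, which is a multiple of $N$.
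\end{proof}

\section{The construction}
\subsection{Kodaira fibrations with coprime invariants}
\begin{proposition}\label{prop:gcd}
For every $g\geq3$ we have $d=1$.
\end{proposition}
\begin{proof}
Let $\varphi\colon\PP^1\to\PP^1$ have degree $2g+2$. Suppose that $b$ of its branch cycles are $3$-cycles and that the others are transpositions. Take a cover $B$ of the target of degree $6$, totally ramified over the branch points of the first kind and unramified over those of the second. Pull back the graph of $\varphi$ to $\PP^1\times B$. Example \ref{exa:double}, with $n=6$ and $b_1=b$, gives a semistable fibration $f_\varphi$ with
\begin{equation}\label{eq:phi}
\chi_{f_\varphi}=3g-b .
\end{equation}
Over a $3$-cycle its local equation is $w^2=z^3-t^6$. The stable model is a simple degeneration, with an elliptic tail attached at a Weierstrass point. The involution $t\mapsto-t$ acts trivially on the hyperelliptic component, and as $-1$ on the tail, whose coordinates are $z/t^2$ and $w/t^3$. So the degeneration is even, and its class vanishes by Proposition \ref{prop:tail}.

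\emph{First example.} Take three $3$-cycles generating $A_4$ with product $1$, followed by the pairs $(1,2k+1,2k+2)^{\pm1}$ for $2\leq k\leq g$. By Riemann's existence theorem these $2g+1$ cycles define a map $\varphi$ as above, with no transpositions. Lemma \ref{lem:class}(ii), Proposition \ref{prop:link}(i) and \eqref{eq:phi} give
\begin{equation}\label{eq:g-1}
d\mid g-1 .
\end{equation}

\emph{Second example, for odd $g$.} Let $s$ be the cycle $i\mapsto i+1$ of $\Z/(2g+2)$, and write it as a product $s_1s_2$ of two involutions. Let $s_3$ be the $3$-cycle on $\{0,2,g+2\}$ for which $ss_3$ has cycle type $(2,g,g)$. Consider the cover of the $v$-line with branch cycles $s_1,s_2,s_3,(ss_3)^{-1}$ over $2,-2,0,\infty$. Pull it back by the dihedral Galois cover $v=t^g+t^{-g}$ and normalize.

The resulting cover $\varphi$ of the $t$-line has a $3$-cycle over each of the $2g$ points with $v=0$. Since $g$ is odd, it has a transposition over $t=0$ and over $t=\infty$. It has no other branching. Its monodromy group contains all conjugates $s^is_3s^{-i}$, so it is transitive, again because $g$ is odd. By the Hurwitz formula the source is $\PP^1$.

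The dihedral group acts compatibly on source and target. Its cyclic subgroup of order $g$ fixes the double zero and the double pole of $\varphi$. Placing these at $z=0,\infty$, we see that the numerator of $\varphi$ is $z^2q(z^g)$, with $q$ as in Proposition \ref{prop:node}. The involution $t\mapsto1/t$ identifies the degenerations at $0$ and $\infty$. So $f_\varphi$ has twelve isomorphic degenerations $\eta$ to which that proposition applies, and its other degenerations have class zero. By \eqref{eq:phi}, $12[\eta]=g$ in $\CG$. Multiplying by $g(g-2)$ gives $d\mid g^2(g-2)$. With \eqref{eq:g-1} this yields $d=1$.

\emph{Third example, for $g=2m$.} We follow Kodaira's double cover construction \cite{Ko67}. Let $C$ have genus $m\geq2$. On its Jacobian take a member of $|2\Theta|$ not containing $0$, and pull it back to $C\times C$ by $(p,q)\mapsto p-q$. The resulting divisor misses the diagonal and has degree $2m$ over each factor. Let $B$ be the disjoint union of its normalized components, repeated according to their multiplicities.

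Then $C\times B\to B$ has two disjoint sections $D_1,D_2$, with $K_C\cdot(D_1+D_2)=8m(m-1)$. After a base change of degree $2^{2m+1}$, the divisor $D_1+D_2$ is $2$-divisible. The double cover branched along it is a smooth family of genus $g$. Its Hodge bundle has total degree $\frac18K_C\cdot(D_1+D_2)$, computed after the base change, that is, $2^{2m+1}m(m-1)$. This multiple of $d$ is prime to $g-1=2m-1$, so $d=1$.
\end{proof}

For a semistable fibration $f$ put $\varepsilon_f=\lambda_M(g)\chi_f-K_f^2$. Thus $\varepsilon_f=e_f$ if $g\geq3$. If $g=2$, the relation $10\lambda=\delta_0+2\delta_1$ gives $\varepsilon_f=\frac12\delta_0\cdot B$.

\begin{lemma}\label{lem:seeds}
For each $g\geq2$ there are semistable fibrations of genus $g$ with $\varepsilon_f=0$ whose numbers $\chi_f$ generate $\Z$. There is also one with $\varepsilon_f=1$.
\end{lemma}
\begin{proof}
For $g\geq3$ use Propositions \ref{prop:gcd} and \ref{prop:tail}(i). Let $g=2$. The first example above still exists, and has $\chi_f=1$ and $\varepsilon_f=0$.

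By Igusa \cite{Ig62}, the Satake compactification is $\operatorname{Proj}\C[E_4,E_6,\chi_{10},\chi_{12}]$, with boundary $\chi_{10}=\chi_{12}=0$. Map $\PP^1$ to it by forms of degrees $2,3,5,6$, general subject to the last two having a common zero $p$. The image meets the boundary only at $p$. It misses the locus of principally polarized abelian surfaces with an automorphism of order greater than two, which has codimension two. By Tsen's theorem the map comes from a genus two curve over $\C(\PP^1)$.

The first Fourier--Jacobi coefficients of $\chi_{10}$ and $\chi_{12}$ have no common zero. So the local equation of $\Delta_0$ has order one at $p$, and the monodromy there is a transvection up to sign. All other local monodromies have order at most two. After a double base change branched at all points with nontrivial monodromy, we get a semistable fibration with $\delta_0\cdot B=2$.
\end{proof}

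\subsection{Slopes near the upper bound}
\begin{proposition}\label{prop:upper}
There is a constant $c_1=c_1(g)>0$ such that, for all integers $\varepsilon\geq0$ and $y\geq c_1(\varepsilon+1)$, some semistable fibration of genus $g$ has $(\chi_f,\varepsilon_f)=(y,\varepsilon)$. If $\varepsilon\geq8g+4$, it can be taken with $\CV_f=\{1\}$.
\end{proposition}
\begin{proof}
Let $B_j$ run over $B_\star$ and the bases of finitely many fibrations as in Lemma \ref{lem:seeds}. By (L), map them birationally onto distinct curves in $Y\times\PP^1$. A general complete intersection surface of high degree containing these curves is irreducible, is smooth at their generic points, and meets $Z\times\PP^1$ in a finite set. Let $S'$ be its normalization.

Take a resolution $S\to S'$ with simple normal crossing exceptional divisor $D$, which includes the inverse image of that finite set. After further blowing up, we may assume that $S$ maps to the coarse space of $\Mbar$, and that the $B_j$ are smooth, disjoint and transversal to $D$. We may also assume that the components of $D$ which meet some $B_j$ are pairwise disjoint. Call these components \emph{marked}. The monodromy around a marked component is a local monodromy of some $B_j$, so it is unipotent on $H^1$.

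Let $H$ be the pullback of a very ample divisor on $S'$. For large $n_j$ the system $|B_j+n_jH|$ has no base point outside $D$, by Serre's theorem on $S'$. It has none outside $B_j$ either. Consider
$$L=k_0H+\sum k_j(B_j+n_jH),\qquad k_0\geq1,\quad k_j\geq0 .$$
The system $|L|$ has finitely many base points and embeds $S\setminus D$. So a general member $B$ is irreducible. It has intersection number zero with the unmarked components, and hence meets $D$ only at smooth points of $D$ on marked components. Therefore the fibration $f$ induced on its normalization is semistable. Its invariants $(\chi_f,\varepsilon_f)$ are intersection numbers, and so are additive in $L$.

The class $H$ has invariants $(y_H,0)$ with $y_H>0$. The class $B_j+n_jH$ has the invariants of $B_j$ plus $(n_jy_H,0)$. So the classes in this list with $\varepsilon=0$ have positive $\lambda$-degrees with greatest common divisor $1$, and they generate all $(y,0)$ with $y$ large. Another class in the list has $\varepsilon=1$. This proves the first assertion.

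If $\varepsilon\geq8g+4$, we may take $k_\star=1$, after enlarging $c_1$. Then $B$ meets a marked component through a critical value of $f_\star$. The local monodromy of $f$ there is a positive power of the Dehn twist along a vanishing cycle of $f_\star$. So Lemma \ref{lem:pi} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\varepsilon=0$ in Proposition \ref{prop:upper}. The signature is $K_f^2-8\chi_f=4y$.
\end{proof}

\subsection{Slopes near the lower bound}
\begin{proposition}\label{prop:lower}
There is a constant $c_2=c_2(g)>0$ such that every $g$-admissible pair with $y\geq c_2\big(gx-4(g-1)y+1\big)$ is attained by a semistable hyperelliptic fibration with simply connected total space.
\end{proposition}
\begin{proof}
Take $a_i,b_j$ as in \eqref{eq:adm}, and put
$$x'=x+\sum2i^2a_i+\sum(2j-1)^2b_j,\qquad y'=y+\sum\tfrac12i(i+1)a_i+\sum j^2b_j .$$
Then $x'$ is even and $gx'=4(g-1)y'$. Hence $x'=2(g-1)n$ and $y'=\frac12gn$ for an integer $n\geq2y/g$, which is even if $g$ is odd. Let $e\in\{0,1\}$ have the parity of $n$. On the Hirzebruch surface $\mathbb F_e$ consider the curves
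$$R\colon\ \sum_{k=0}^{2g+2}A_k(t)z^k=0,\qquad\deg A_k\leq n+e(g+1-k).$$
They are $2$-divisible and have the numerical class required in Example \ref{exa:double}.

Put $r=\sum a_i+\sum b_j$, so that $r\leq gx-4(g-1)y$. At $r$ points of the base, prescribe the equation modulo $t^{2g+3}$, where $t$ now denotes a local parameter. We use $(z^{2i+2}-t^{2i+2})q(z)$ at $a_i$ points and $(z^{2j+1}-t^{4j+2})q(z)$ at $b_j$ points. In each case $q$ is square-free of the complementary degree, with $q(0)\neq0$.

For suitable $c_2$ we have $n-g-1\geq(2g+3)(r+2)$. The same jets can then still be prescribed freely at any two further points. So a general such $R$ is smooth outside the $r$ chosen fibers, contains no fiber, and has only simple tangencies with the other fibers. By \eqref{eq:double} it gives a semistable fibration with invariants $(x,y)$.

We may also prescribe the equation $z^{2g+1}-t$ at one more point. The resulting fibration over $\PP^1$ has no multiple fiber and has a simply connected fiber. Its total space is therefore simply connected \cite{Xi91}. The curves $R$ which are smooth outside the $r$ chosen fibers form a connected family with simultaneous canonical resolution. Hence the general surface is simply connected too.
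\end{proof}

By \eqref{eq:double}, the invariants of the fibrations just constructed generate $\Z^2$. It suffices to vary $a_1$ and $b_1$ if $g\geq3$, and $n$ and $b_1$ if $g=2$.

\subsection{Intermediate slopes}
\begin{proposition}\label{prop:mid}
Let $\mu$ be a real number with $4(g-1)/g<12-\mu<\lambda_M(g)$. Then every pair of integers $(x,y)$ with $y$ sufficiently large and $x/y$ sufficiently near $12-\mu$ is attained by a semistable fibration of genus $g$ with $\CV_f=\{1\}$.
\end{proposition}
\begin{proof}
Put $D_\mu=\delta-\mu\lambda$.

\emph{Step 1. For $\CX=\Hbar$ or for $\CX=\Mbar$, neither $D_\mu$ nor $-D_\mu$ is pseudo-effective on $\CX$.}

The pseudo-effective cone of $\Hbar$ is the simplicial cone spanned by the boundary classes $\xi_i,\delta_j$ \cite{KM13}. By \cite{CH88} we have $\delta=\xi_0+2\sum_{i\geq1}\xi_i+\sum_{j\geq1}\delta_j$ and
$$(8g+4)\lambda=g\xi_0+\sum_{i\geq1}2(i+1)(g-i)\xi_i+\sum_{j\geq1}4j(g-j)\delta_j .$$
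The coefficients of $\xi_0$ and $\delta_{[g/2]}$ in $D_\mu$ have opposite signs when
$$\frac{2g+1}{[g^2/4]}<\mu<8+\frac4g .$$
For $g=2$ this is the whole range.

For $g\geq3$, a general complete intersection curve from the Satake compactification misses $\Delta$. So $D_\mu$ is not pseudo-effective on $\Mbar$ for $\mu>0$. On $\overline{\CM}_{g,1}$ the class $\psi$ is nef, and Pandharipande \cite{Pa12} computes
$$\psi^{3g-3}\cdot\delta_0=\frac{60}{g+4}\,\psi^{3g-3}\cdot\lambda>0 .$$
So $-D_\mu$ is not pseudo-effective for $\mu<60/(g+4)$. The two ranges overlap, because $\frac{2g+1}{[g^2/4]}\leq\frac{8g+4}{g^2-1}<\frac{60}{g+4}$.

\emph{Step 2. Passing to a variety.} Let $B_j\to\Hbar\subset\CX$ be $B_\star$ together with finitely many semistable hyperelliptic fibrations whose invariants generate $\Z^2$. We construct a smooth projective variety $M$, generically finite over $\CX$, to which all $B_j$ lift. The method is that of Kresch--Vistoli \cite{KV04}.

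Take the projectivization of a sum of $r>\dim\CX$ copies of the bundle of tricanonical forms on $\CX$. Its coarse space is projective. The points with nontrivial stabilizer have codimension at least $r$ in each fiber. So the $B_j$ have lifts which avoid these points and are birational onto distinct images. Cut the coarse space down to dimension $\dim\CX$ by general hypersurfaces of high degree through these images. The result is irreducible, avoids the points with nontrivial stabilizer, meets every fiber, and is smooth at the generic points of the $B_j$. Let $M$ be a resolution. By the Lang--Nishimura lemma, the $B_j$ lift to every smooth projective birational model of $M$.

\emph{Step 3. Passing to a surface.} By \cite{BDPP13}, a class which is not pseudo-effective is negative on a complete intersection curve of ample divisors on some modification. Let $m=\dim M-1$. After modifying $M$ and perturbing, we have ample rational classes $H_i,H_i'$ with
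$$D_\mu H_1\cdots H_m<0<D_\mu H_1'\cdots H_m' ,$$
such that none of the numbers $D_\mu H_1'\cdots H_i'H_{i+1}\cdots H_m$ vanishes. Two consecutive ones have opposite signs. Their $m-1$ common factors define a surface class.

Represent a multiple of this class by a general complete intersection through the $B_j$, and let $S$ be a resolution. Then $S$ is irreducible, carries a generically smooth family of stable curves, and contains the $B_j$ birationally. The class $D_\mu$ takes both signs on the nef cone of $S$. Hence $D_\mu\cdot A=0$ for some ample real class $A$. Also $\lambda\cdot A>0$, since $\lambda$ is nef and nonzero on $S$.

\emph{Step 4. Choosing the curve.} The homomorphism $\ell=(\lambda,\delta)\colon\mathrm{NS}(S)\to\Z^2$ is surjective, thanks to the curves $B_j$. Choose a closed conical neighborhood $\mathcal C$ of $A$ whose nonzero elements are ample. Its image contains a sector around the ray through $(1,\mu)$. Each lattice point $(y,12y-x)$ of this sector is $\ell(L)$ for an integral class $L$ at bounded distance from $\mathcal C$.

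Fix a very ample $H_0$. For large $y$ the class $L-K_S-4H_0$ is ample, so $L$ is very ample. A general member of $|L|$ gives a semistable fibration with invariants $(x,y)$. It meets, at a general point, the component of $\Delta|_S$ through a critical value of $f_\star$. Hence $\CV_f=\{1\}$ by Lemma \ref{lem:pi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Admissibility is necessary for large $y$ by \eqref{eq:cone} and Lemma \ref{lem:nec}. Conversely, let $(x,y)$ be admissible, with $y$ large. Proposition \ref{prop:upper} applies if $\lambda_M(g)y-x\leq y/(2c_1)$. Proposition \ref{prop:lower} applies if $gx-4(g-1)y\leq y/(2c_2)$. The remaining quotients $x/y$ lie in a compact subinterval of $\big(4(g-1)/g,\lambda_M(g)\big)$. This interval is covered by finitely many of the neighborhoods given by Proposition \ref{prop:mid}. In each case the fibration has the additional properties stated.
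\end{proof}

\begin{remark}
The proof gives no explicit value for $y_0(g)$, and it does not determine the finitely many exceptional pairs. We also do not claim that the width $8g+4$ in the statement on $\CV_f$ is optimal. For $g\geq3$ some restriction is needed, since a Kodaira fibration has nontrivial vertical fundamental group.
\end{remark}

\end{document}
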